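\documentclass{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{esint}
\usepackage{a4wide}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{{\rm X}}
\newcommand{\Y}{{\rm Y}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\CAT}{{\sf CAT}}
\renewcommand{\d}{{\rm d}}
\newcommand{\Lip}{{\rm Lip}}
\newcommand{\lims}{\varlimsup}
\newcommand{\limi}{\varliminf}
\newcommand{\eps}{\varepsilon}
\newcommand{\weakto}{\rightharpoonup}
\newcommand{\nchi}{{\raise.3ex\hbox{$\chi$}}}
\newcommand{\md}{{\sf md}}
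\newcommand{\E}{{\sf E}}
\newcommand{\F}{{\sf F}}
\newcommand{\G}{{\sf G}}
\newcommand{\J}{{\sf J}}
\newcommand{\Res}{{\sf R}}
\newcommand{\St}{{\sf S}}
\newcommand{\h}{{\sf h}}
\newcommand{\hk}{{\sf k}}
\newcommand{\en}{{\sf e}}
\newcommand{\var}{{\sf v}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\fr}{\penalty-20\null\hfill$\blacksquare$}
\DeclareMathOperator*{\esssup}{\rm ess-sup}

\begin{document}

\title{Lipschitz regularity of $p$-harmonic maps from $\RCD$ to $\CAT(0)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $p\in(1,\infty)$ the $p$-harmonic maps from an open subset of an $\RCD(K,N)$ space to a $\CAT(0)$ space are locally Lipschitz, with a scale invariant estimate. For $p\neq2$ this appears to be new even when the source is a Euclidean ball.

The proof rests on a Kato inequality for the Korevaar-Schoen energy density. From the same inequality we obtain:
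\begin{itemize}
\item[-] a Bochner-Eells-Sampson inequality for all maps with square integrable Laplacian, harmonic or not, which answers a question of Gigli,
\item[-] the Bakry-\'Emery estimate for the energy density along the harmonic map heat flow.
\end{itemize}
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $u$ be a smooth map from a Riemannian manifold with Ricci curvature $\geq K$ to one with non-positive sectional curvature, let $\Delta u$ be its tension field and let $|\d u|$ be the Hilbert-Schmidt norm of its differential. The work of Eells and Sampson \cite{ES} is built on the inequality
\begin{equation}
\label{eq:besintro}
\tfrac12\Delta|\d u|^2\geq\big|\d|\d u|\big|^2+\la\d u,\nabla\Delta u\ra+K|\d u|^2.
\end{equation}
It holds for every map, and for this reason it controls the gradient in many different problems: for harmonic maps, for the harmonic map heat flow and, by a computation which goes back to Uhlenbeck \cite{Uhl}, for the minimizers of
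\begin{equation}
\label{eq:pen}
\int|\d u|^p,\qquad p\in(1,\infty),
\end{equation}
called $p$-harmonic maps (see also \cite{AF89}, \cite{HL}, \cite{DF}). Apart from $p$, the resulting Lipschitz estimates depend only on the curvature bounds and on the dimension of the source. One thus expects them to hold for maps from an $\RCD(K,N)$ space $\X$ to a $\CAT(0)$ space $\Y$. The question is meaningful thanks to Gigli and Tyulenev \cite{GT}, who constructed the Korevaar-Schoen energy density in this setting and identified it with a multiple of $|\d u|$.

For $p=2$ much is known. Harmonic maps with singular targets were shown to be Lipschitz by Gromov-Schoen \cite{GS} and Korevaar-Schoen \cite{KS} on smooth sources, by Zhang-Zhu \cite{ZZ18} on Alexandrov spaces, and by Mondino-Semola \cite{MS} and Gigli \cite{Gigli} on $\RCD(K,N)$ spaces; see also \cite{Gen} for $\CAT(\kappa)$ targets and the related \cite{HW}. Lipschitz regularity of the heat flow is obtained in \cite{LSSW}, \cite{ZZ26} for smooth sources and in \cite{HZZ} for $\RCD(K,N)$ ones. Bochner inequalities for harmonic maps are proved in \cite{Freidin} for the energy density on smooth sources, and in \cite{ZZZ}, \cite{MS}, \cite{Gigli} for the operator norm of $\d u$. In the introduction of \cite{Gigli} it is asked whether the inequality for the Hilbert-Schmidt norm holds on $\RCD$ spaces and, as the more important problem, whether it has a version for maps that are not harmonic.

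For $p\neq2$ the picture is different. Real valued $p$-harmonic functions on $\RCD(K,N)$ spaces are Lipschitz by the works of Benatti-Violo \cite{BV} and Schulz-Violo \cite{SV}, whose approximation schemes use the linear structure of the target. For $\CAT(0)$ targets the closest result we know of is the H\"older continuity obtained by Guo and Xiang \cite{GX} for $p\geq2$, smooth sources and maps with relatively compact range. The methods used for $p=2$ rely on differential inequalities for the distance between values of harmonic maps, and these have no evident counterpart for other exponents, already when $\Y=\R^m$. The classical substitute is to differentiate the equation and to derive a scalar inequality for $|\d u|$. This requires the Hilbert-Schmidt norm, because it is the one appearing in the coefficients, and it requires second derivatives of a map which is not harmonic.

\bigskip

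In this paper we treat all the exponents. For $\X$ an $\RCD(K,N)$ space, $\Omega\subset\X$ open and $\Y$ any complete $\CAT(0)$ space, our results are the following:
\begin{itemize}
\item[i)] For every $p\in(1,\infty)$, every $p$-harmonic map $u:\Omega\to\Y$ is locally Lipschitz. More precisely, if $B_{2r}(x)\subset\Omega$ then
\[
\Lip(u|_{B_r(x)})\leq\frac{C(p,N,K^-r^2)}r\inf_{y\in\Y}\Big(\fint_{B_{2r}(x)}\sfd_\Y^p(u,y)\,\d\mm\Big)^{\frac1p},
\]
and moreover $|\d u|^{p/2}\in W^{1,2}_{loc}(\Omega)$ (Theorem \ref{thm:main}). For $K=0$ a Liouville theorem follows (Corollary \ref{cor:liou}).
\item[ii)] Inequality \eqref{eq:besintro} holds for every map whose Laplacian, in the sense of Gigli-Nobili \cite{GN}, is in $L^2$ (Theorem \ref{thm:bes}). The term $\la\d u,\nabla\Delta u\ra$ is read as ${\rm div}\la\d u,\Delta u\ra-|\Delta u|^2$.
\item[iii)] Along the harmonic map heat flow we have $(\partial_t-\Delta+K)|\d u_t|\leq0$, and if $\Omega=\X$ then $|\d u_t|\leq e^{-Kt}\h_t|\d u_0|$, where $\h_t$ is the heat flow on functions (Theorem \ref{thm:flow}).
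\end{itemize}

Let us describe the argument, for simplicity in the case $\Omega=\X$. Let $\J_\tau u$ be the minimizer of $w\mapsto\int\frac12|\d w|^2+\frac1{2\tau}\sfd_\Y^2(w,u)\,\d\mm$. All three results come from a Kato inequality for $|\d\J_\tau u|$, whose integrated form is
\begin{equation}
\label{eq:domintro}
|\d\J_\tau u|\leq(1+\tau K-\tau\Delta)^{-1}|\d u|.
\end{equation}
To prove it we approximate the Dirichlet energy by means of the heat kernel, so that minimizers become fixed points of a barycenter map. This idea is due to Jost \cite{Jost}, and Sturm \cite{Sturm} used such barycenter maps to propagate Lipschitz bounds. In order to estimate the Hilbert-Schmidt norm rather than the Lipschitz constant, we test the barycenter against $1$-Lipschitz maps $F:\Y\to\R^n$ built from its own differential. This reduces the matter to the linear Bakry-\'Emery estimates.

By \eqref{eq:domintro}, $\J_\tau u$ is a good competitor for \emph{every} convex increasing function of $|\d u|$, and we use it in place of difference quotients. This is in the spirit of the flow interchange technique of \cite{MMS}. If $u$ is $p$-harmonic and $\en:=|\d u|$, moving $u$ towards $\J_\tau u$ with speed $\varphi\geq0$ and letting $\tau\downarrow0$ formally leads to
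\[
\int(p-1)\varphi\,\en^{p-2}|\d\en|^2+\en^{p-1}\la\d\en-\vartheta,\d\varphi\ra+K\varphi\,\en^p\,\d\mm\leq0,\qquad\text{where }\ \vartheta:=\en^{-1}\la\d u,\Delta u\ra.
\]
In the smooth case the $p$-Laplace equation determines $\vartheta$ and one recovers Uhlenbeck's inequality. With a singular target, minimality only gives one-sided information and we do not identify $\vartheta$. We show instead that
\[
|\vartheta|^2\leq(2-p)\la\vartheta,\d\en\ra,
\]
and for every $p>1$ this is enough to run Moser's iteration.

\bigskip

We end with two comments on the scope of the results. The energy \eqref{eq:pen} is the one customary for maps between manifolds. For $p\neq2$ it differs from the functional $\E_p$ of \cite{KS}, \cite{GT}, whose integrand is not a function of $|\d u|$ even for smooth maps, and we make no claim about the minimizers of the latter. Also, the second order term in $(ii)$ is the one written in \eqref{eq:besintro}: we do not construct a Hessian of $u$.

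\section{Preliminaries}

\subsection{Calculus and heat flow on $\RCD$ spaces}
Throughout the paper $(\X,\sfd,\mm)$ is an $\RCD(K,N)$ space with $K\in\R$, $N\in[1,\infty)$ and ${\rm supp}(\mm)=\X$, not reduced to a point. It is proper, geodesic, uniformly locally doubling and supports a Poincar\'e inequality. Hence the differential of a Sobolev function does not depend on the exponent, and the Sobolev and Rellich theorems hold, with constants that on balls of radius $r$ depend only on $N$, $K^-r^2$ and the exponent (see \cite{Cheeger}, \cite{HKST}).

By \emph{good cut-off} we mean a non-negative Lipschitz function $\psi\in D(\Delta)$ with compact support and $\Delta\psi\in L^\infty$. If $A\subset U$ with $A$ compact and $U$ open, there is a good cut-off supported in $U$ with $\nchi_A\leq\psi\leq1$, see \cite{AMS}.

The space $\X$ is strongly rectifiable of some dimension $n$, see \cite[Sections 2.4 and 4.1]{GT} and the references therein. Thus up to a negligible set it is a countable union of Borel sets $U$, the \emph{charts}, each biLipschitz to a subset of $\R^n$ on which $\mm$ is equivalent to the Lebesgue measure. We identify $U$ with this subset. Vector fields on $U$ are then Borel maps to $\R^n$, and their pointwise norm comes from a Borel family of scalar products $g_x$. If a Sobolev function is Lipschitz on $U$, its differential is a.e.\ the classical differential of its restriction to $U$. For $f=(f_1,\ldots,f_k)$ we put $|\d f|^2:=\sum_i|\d f_i|^2$.

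The heat flow $\h_t$ preserves constants and has a symmetric kernel $\hk_t(x,x')$. Both $\hk_t$ and its gradient satisfy Gaussian upper bounds \cite{JLZ}. In particular $\h_t$ is continuous from $L^2(\X)$ to the space of Lipschitz functions on any given ball. Also, by Rademacher's theorem, Fubini's theorem and dominated convergence, for $\mm$-a.e.\ $x$ \emph{all} the functions $\h_tf$ with $f\in L^2(\X)+\R$ are differentiable at $x$ and
\begin{equation}
\label{eq:dk}
\d\h_tf(x)=\int f(x')\,\d_x\hk_t(x,x')\,\d\mm(x').
\end{equation}
For $f$ with values in $\R^k$ we have, $\mm$-a.e.,
\begin{align}
\label{eq:be}
|\d\h_tf|&\leq e^{-Kt}\h_t|\d f|&&\text{if }f\in W^{1,2},\\
\label{eq:rp}
|\d\h_tf|^2&\leq\frac{e^{2K^-t}}{2t}\big(\h_t|f|^2-|\h_tf|^2\big)&&\text{if }f\in L^2.
\end{align}
For $k=1$ see \cite{Sav} and \cite{AGS15}. The general case follows by Minkowski's inequality and by summation, respectively.

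We shall use Moser's iteration in the following form. For $M>1$ put $z_M:=\min\{\max\{z,M^{-1}\},M\}$.
\begin{lemma}[Moser's iteration]\label{le:moser}
Let $q\in(1,\infty)$ and let $z\in W^{1,q}(B_r(x))$ be non-negative. Assume that
\begin{equation}
\label{eq:moser}
\int\eta^qz_M^\beta|\d z|^q\,\d\mm\leq C_0\int\big(|\d\eta|^q+r^{-q}\eta^q\big)z_M^\beta z^q\,\d\mm
\end{equation}
for all $\beta\geq0$, $M>1$ and all Lipschitz $\eta\geq0$ with compact support in $B_r(x)$. Then
\[
\esssup_{B_{r/2}(x)}z^q\leq C(C_0,q,N,K^-r^2)\fint_{B_r(x)}z^q\,\d\mm.
\]
\end{lemma}
\begin{proof}
We have $|\d(\eta z_M^{\beta/q}z)|\leq z_M^{\beta/q}\big(z|\d\eta|+(1+\beta)\eta|\d z|\big)$. Apply the Sobolev inequality, use \eqref{eq:moser} and let $M\to\infty$. For some $\gamma=\gamma(q,N)>1$ and all $\frac r2\leq r'<r''\leq r$ we get
\[
\Big(\fint_{B_{r'}(x)}z^{\gamma(\beta+q)}\,\d\mm\Big)^{\frac1\gamma}\leq C\Big(\frac{(1+\beta)r}{r''-r'}\Big)^q\fint_{B_{r''}(x)}z^{\beta+q}\,\d\mm.
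\]
It remains to iterate with $\beta+q=q\gamma^k$ and radii $\frac r2(1+2^{-k})$, $k\geq0$.
\end{proof}

\subsection{$\CAT(0)$ spaces and their tangent cones}
For the material in this section see \cite{BH}, \cite{Bac} and \cite[Section 2.1]{KS}. We fix a complete $\CAT(0)$ space $(\Y,\sfd_\Y)$ and $\bar y\in\Y$, and denote by $s\mapsto\G^{a,b}_s$, $s\in[0,1]$, the geodesic from $a$ to $b$. For all $a,b,a',b',y\in\Y$ we have
\begin{gather}
\label{eq:cat}
\sfd_\Y^2(y,\G_s^{a,b})\leq(1-s)\sfd_\Y^2(y,a)+s\,\sfd^2_\Y(y,b)-s(1-s)\sfd_\Y^2(a,b),\\
\label{eq:quad}
\big|\sfd_\Y^2(a,b')+\sfd_\Y^2(a',b)-\sfd_\Y^2(a,b)-\sfd_\Y^2(a',b')\big|\leq2\,\sfd_\Y(a,a')\,\sfd_\Y(b,b'),\\
\label{eq:mid}
\sfd_\Y^2(\G^{a,b}_{1/2},\G^{a',b'}_{1/2})+\tfrac14\big(\sfd_\Y(a,b)-\sfd_\Y(a',b')\big)^2\leq\tfrac12\sfd_\Y^2(a,a')+\tfrac12\sfd_\Y^2(b,b').
\end{gather}
We assume that $\Y$ is separable. This is not restrictive: our maps have separable range by definition, and $\Y$ can be replaced by the closed convex hull of the ranges of the data, because the projection onto this set is $1$-Lipschitz.

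The tangent cone $(T_y\Y,\sfd_y)$ is a complete $\CAT(0)$ space. The map $\log_y:\Y\to T_y\Y$, which sends $b$ to the initial velocity of $\G^{y,b}$, is $1$-Lipschitz, and the multiples of its values are dense. The scalar product $\la\xi,\eta\ra:=\frac12(|\xi|^2+|\eta|^2-\sfd_y^2(\xi,\eta))$ is positively homogeneous in each entry, and
\begin{equation}
\label{eq:fv}
\frac{\d}{\d s}\Big|_{s=0^+}\tfrac12\sfd_\Y^2(\G^{y,b}_s,a)=-\la\log_yb,\log_ya\ra.
\end{equation}
Inequality \eqref{eq:quad} in $T_y\Y$ shows that for $\xi,\xi'\in T_y\Y$
\begin{equation}
\label{eq:lipcone}
\text{the function }\ \la\xi,\log_y\cdot\,\ra-\la\xi',\log_y\cdot\,\ra\ \text{ is $\sfd_y(\xi,\xi')$-Lipschitz on $\Y$.}
\end{equation}
In particular $\la\xi,\log_y\cdot\,\ra$ is $|\xi|$-Lipschitz.

For $\Omega\subset\X$ open, the space $L^2(\Omega,\Y)$ of Borel maps with $\sfd_\Y(u,\bar y)\in L^2(\Omega)$ is again a complete $\CAT(0)$ space, with pointwise geodesics. In such a space a decreasing sequence of non-empty, bounded, closed and convex sets has non-empty intersection. Hence a convex and lower semicontinuous functional with bounded sublevels has a minimizer $w$. If the functional $\F$ is $\lambda$-convex with $\lambda>0$, then
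\begin{equation}
\label{eq:strong}
\F(w')\geq\F(w)+\tfrac\lambda2\sfd^2(w',w)\qquad\forall w'.
\end{equation}

\subsection{Sobolev maps and their differential}
Let $p\in(1,\infty)$. A map $u\in L^p_{loc}(\Omega,\Y)$ belongs to $W^{1,p}_{loc}(\Omega,\Y)$ if there is $G\in L^p_{loc}(\Omega)$ such that $f\circ u\in W^{1,p}_{loc}(\Omega)$ and $|\d(f\circ u)|\leq G$ for every $1$-Lipschitz $f:\Y\to\R$. It belongs to $W^{1,p}(\Omega,\Y)$ if moreover $\sfd_\Y(u,\bar y),G\in L^p(\Omega)$. By \cite[Section 2.3]{GT}, the local condition is equivalent to the validity, locally and outside a negligible set, of
\begin{equation}
\label{eq:haj}
\sfd_\Y(u(x),u(x'))\leq\sfd(x,x')\big(H(x)+H(x')\big)
\end{equation}
for some $H\in L^p$, which can be taken to be a multiple of a maximal function of $G$.

Therefore, given finitely many Sobolev maps, we can refine the charts so that all the maps are Lipschitz on each of them. They then extend to Lipschitz maps from $\R^n$ to $\Y$ by \cite{LS}. We shall do so without further mention. The following result is due to Lytchak \cite{Lyt}; see also \cite{DMGSP} for the case of curves.
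\begin{theorem}[Differentiability]\label{thm:lyt}
Let $u:\R^n\to\Y$ be Lipschitz. Then for a.e.\ $x$ there is a positively homogeneous map $\d u_x:\R^n\to T_{u(x)}\Y$ such that
\[
\sfd_{u(x)}\big(\log_{u(x)}u(x+v),\d u_x(v)\big)=o(|v|),\qquad\sfd_{u(x)}\big(\d u_x(v),\d u_x(v')\big)=\md_x(u)(v-v'),
\]
where the seminorm $\md_x(u)$ is the metric differential of $u$ at $x$.
\end{theorem}

\section{First order calculus for $\CAT(0)$-valued maps}

\subsection{A duality formula for the energy density}
Here we show that the energy density is detected by post-composition with $1$-Lipschitz maps into $\R^n$.
\begin{lemma}\label{le:reg}
Let $u\in W^{1,p}_{loc}(\Omega,\Y)$. Then for $\mm$-a.e.\ $x\in\Omega$ the following hold:
\begin{itemize}
\item[i)] for every $\eta\in T_{u(x)}\Y$ the function $v\mapsto\la\d u_x(v),\eta\ra$ is linear,
\item[ii)] for every $y\in\Y$ the function $\frac12\sfd_\Y^2(u,y)$ is differentiable at $x$, with differential $-\la\d u_x(\cdot),\log_{u(x)}y\ra$.
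\end{itemize}
\end{lemma}
\begin{proof}
Let $(y_j)$ be dense in $\Y$. Pick $x$ where Theorem \ref{thm:lyt} applies and where each $\frac12\sfd_\Y^2(u,y_j)$ is differentiable, with differential $\ell_j$. Since $\log_{u(x)}$ is $1$-Lipschitz, we have
\[
\ell_j(\pm v)\geq-\la\d u_x(\pm v),\log_{u(x)}y_j\ra.
\]
The origin is the midpoint of $\d u_x(v)$ and $\d u_x(-v)$, so by \eqref{eq:cat} in $T_{u(x)}\Y$ the two right hand sides have non-negative sum. The left hand sides add up to zero, hence equality holds. This is $(ii)$ for $y=y_j$. By \eqref{eq:quad} the increments of $\sfd_\Y^2(u,y)$ and $\sfd_\Y^2(u,y_j)$ between $x$ and $x+v$ differ by at most $2\,\Lip(u)|v|\,\sfd_\Y(y,y_j)$, so $(ii)$ holds for every $y$. Then $(i)$ follows by homogeneity and density.
\end{proof}
We call \emph{regular} for $u$ the density points of the charts where Theorem \ref{thm:lyt} and Lemma \ref{le:reg} hold. At such a point $\la\d u_x(v),\d u_x(v')\ra$ is a symmetric bilinear form. We fix a $g_x$-orthonormal base $v_1,\ldots,v_n$ which diagonalizes it and put
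\[
\lambda_i:=\md_x(u)(v_i),\qquad|\d u|(x):=\Big(\sum_i\lambda_i^2\Big)^{\frac12}.
\]
Any other $g_x$-orthonormal base gives the same value of $|\d u|(x)$. This is the Hilbert-Schmidt norm of the differential. In the notation of \cite[Section 6]{GT} it is $|\d u|_{\sf HS}=\sqrt{n+2}\,{\rm e}_2[u]$; we drop the subscript because the operator norm will play no role. Clearly $|\d u|=|\d w|$ a.e.\ on $\{u=w\}$.

Define $F_x=(F_x^1,\ldots,F_x^n):\Y\to\R^n$ by
\begin{equation}
\label{eq:Fx}
\lambda_iF_x^i(y)=\la\d u_x(v_i),\log_{u(x)}y\ra,\qquad\text{with }F^i_x:=0\text{ if }\lambda_i=0.
\end{equation}
For $c\in\R^n$ we have $c\cdot F_x=\la\d u_x(v),\log_{u(x)}\cdot\,\ra$, where $v:=\sum_{\lambda_i>0}c_i\lambda_i^{-1}v_i$, and $|\d u_x(v)|\leq|c|$. Thus \emph{$F_x$ is $1$-Lipschitz} by \eqref{eq:lipcone}. Moreover $F_x\circ u$ is differentiable at $x$, with $\d(F^i_x\circ u)(v_j)=\lambda_i\delta_{ij}$.

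\begin{proposition}[Duality formula]\label{prop:dual}
Let $u\in W^{1,p}_{loc}(\Omega,\Y)$. Then $|\d u|$ is the essential supremum of $|\d(F\circ u)|$ among all $1$-Lipschitz maps $F:\Y\to\R^n$.
\end{proposition}
\begin{proof}
Call $G$ the essential supremum. The bound $|\d(F\circ u)(v)|\leq\md_x(u)(v)$ gives $G\leq|\d u|$. Conversely, let $x$ be a regular point in a chart $U$ at which $G$ and $g$ are approximately continuous. The map $F_x\circ u$ is Lipschitz on $\R^n$ and differentiable at $x$, so the averages of its differential over small balls centered at $x$ converge to its differential at $x$. Since $|\d(F_x\circ u)|\leq G$ a.e.\ on $U$ and $x$ is a density point of $U$, we get $|\d u|(x)=|\d(F_x\circ u)|(x)\leq G(x)$.
\end{proof}

\begin{corollary}[Closure]\label{cor:clos}
Let $u_k\in W^{1,q}_{loc}(\Omega,\Y)$, $q\in(1,\infty)$, converge to $u$ in $L^q_{loc}$.
\begin{itemize}
\item[i)] If $|\d u_k|\leq G_k$ and $G_k\weakto G$ in $L^q_{loc}(\Omega)$, then $u\in W^{1,q}_{loc}(\Omega,\Y)$ and $|\d u|\leq G$.
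\item[ii)] If $q=2$ and $\lims_k\int_\Omega|\d u_k|^2\,\d\mm\leq\int_\Omega|\d u|^2\,\d\mm<\infty$, then $|\d u_k|\to|\d u|$ in $L^2(\Omega)$.
\end{itemize}
\end{corollary}
\begin{proof}
For $F:\Y\to\R^n$ $1$-Lipschitz, the closure of the differential of functions gives $\d(F\circ u_k)\weakto\d(F\circ u)$. Hence $|\d(F\circ u)|\leq G$, and $(i)$ follows from Proposition \ref{prop:dual}. In case $(ii)$, every weak limit of $(|\d u_k|)$ is $\geq|\d u|$ by $(i)$, so the bound on the norms forces equality and strong convergence.
\end{proof}

\subsection{Interpolation and first variation}
For Sobolev maps $u,w$ we define the $1$-form
\[
\omega_{u,w}:=\la\d u(\cdot),\log_uw\ra,\qquad\text{so that}\qquad|\omega_{u,w}|\leq|\d u|\,\sfd_\Y(u,w).
\]
Lemma \ref{le:reg} and \eqref{eq:quad} give
\begin{equation}
\label{eq:omsum}
\omega_{u,w}+\omega_{w,u}=-\tfrac12\d\big(\sfd_\Y^2(u,w)\big).
\end{equation}
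For $\varphi:\Omega\to[0,1]$ we write $\G^{u,w}_\varphi$ for the map $x\mapsto\G^{u(x),w(x)}_{\varphi(x)}$. The distance between its values at $x$ and $x'$ is at most
\begin{equation}
\label{eq:intsob}
\sfd_\Y(u(x),u(x'))+\sfd_\Y(w(x),w(x'))+|\varphi(x)-\varphi(x')|\min_{\{x,x'\}}\sfd_\Y(u,w).
\end{equation}
Thus, by \eqref{eq:haj}, if $u,w\in W^{1,p}_{loc}$ then $\G^{u,w}_\varphi\in W^{1,p}_{loc}$, provided that either $\varphi$ is Lipschitz, or $\varphi\in W^{1,p}_{loc}$ and $\Y$ is bounded.

\begin{lemma}\label{le:int}
If $u,w,\varphi$ and $\G^{u,w}_\varphi$ are locally Sobolev, then $\mm$-a.e.\ we have
\begin{equation}
\label{eq:int}
|\d\G^{u,w}_\varphi|^2\leq\big((1-\varphi)|\d u|+\varphi|\d w|\big)^2+2\la(1-\varphi)\omega_{u,w}-\varphi\,\omega_{w,u},\d\varphi\ra+\sfd_\Y^2(u,w)|\d\varphi|^2.
\end{equation}
\end{lemma}
\begin{proof}
Let $x$ be regular for all the maps involved. Denote by $a,b,s$ the values of $u,w,\varphi$ at $x$ and by $a',b',s'$ those at a point $x+v$ of the same chart. Write $|ab|$ for $\sfd_\Y(a,b)$ and put $\delta:=s'-s$. Applying \eqref{eq:cat} to both geodesics and rearranging we get
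\[
\begin{split}
\sfd_\Y^2(\G^{a,b}_s,\G^{a',b'}_{s'})\leq{}&(1-s)(1-s')|aa'|^2+ss'|bb'|^2+s(1-s)\big(|ab'|^2+|a'b|^2-|ab|^2-|a'b'|^2\big)\\
&+\delta(1-s)\big(|ab'|^2-|a'b'|^2\big)+\delta s\big(|a'b'|^2-|a'b|^2\big)+\delta^2|a'b'|^2.
\end{split}
\]
By \eqref{eq:quad} the first line is at most $((1-s)|aa'|+s|bb'|)^2+O(|v|^3)$. By \eqref{eq:quad} and Lemma \ref{le:reg} the two differences in the second line are $2\omega_{u,w}(v)+o(|v|)$ and $-2\omega_{w,u}(v)+o(|v|)$. Hence
\[
\begin{split}
\md_x(\G^{u,w}_\varphi)(v)^2\leq{}&\big((1-s)\md_x(u)(v)+s\,\md_x(w)(v)\big)^2\\
&+2\,\d\varphi(v)\big((1-s)\omega_{u,w}(v)-s\,\omega_{w,u}(v)\big)+|ab|^2\d\varphi(v)^2
\end{split}
\]
for every $v\in\R^n$. We conclude by adding over an orthonormal base and using Minkowski's inequality.
\end{proof}
In particular $|\d\G^{u,w}_s|\leq(1-s)|\d u|+s|\d w|$ for constant $s$. Therefore $\int\Psi(|\d u|)\,\d\mm$ is convex in $u$ whenever $\Psi$ is convex and non-decreasing.

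\begin{corollary}[First variation]\label{cor:fv}
Let $a:[0,\infty)\to[0,\infty)$ be continuous and bounded, and put $\Psi(s):=\int_0^s\sigma a(\sigma)\,\d\sigma$. Let $u,w\in W^{1,2}(\Omega,\Y)$ and let $\varphi\geq0$ be bounded. Assume that either $\varphi$ is Lipschitz, or $\varphi\in W^{1,2}(\Omega)$ and $\Y$ is bounded. Then
\[
\lims_{s\downarrow0}\int_\Omega\frac{\Psi(|\d\G^{u,w}_{s\varphi}|)-\Psi(|\d u|)}s\,\d\mm\leq\int_\Omega a(|\d u|)\Big(\varphi|\d u|\big(|\d w|-|\d u|\big)+\la\omega_{u,w},\d\varphi\ra\Big)\d\mm.
\]
\end{corollary}
\begin{proof}
Let $A_s$ be the right hand side of \eqref{eq:int} with $s\varphi$ in place of $\varphi$. Then $|A_s-A_0|/s$ is bounded by a multiple of $|\d u|^2+|\d w|^2+\sfd_\Y^2(u,w)|\d\varphi|^2\in L^1(\Omega)$. The function $A\mapsto\Psi(\sqrt A)$ is non-decreasing, with bounded and continuous derivative $\frac12a(\sqrt A)$. The claim follows by dominated convergence.
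\end{proof}

\section{Kato's inequality for the energy density}

\subsection{The energy at positive time}
For $u\in L^2(\X,\Y)$ we put $\E(u):=\frac12\int|\d u|^2\,\d\mm$ if $u\in W^{1,2}(\X,\Y)$ and $\E(u):=+\infty$ otherwise. This functional is convex and lower semicontinuous. For $t>0$ we define
\[
\var_t[u](x):=\int\sfd_\Y^2(u(x),u(x'))\,\hk_t(x,x')\,\d\mm(x'),\qquad\E_t(u):=\frac1{4t}\int\var_t[u]\,\d\mm,
\]
so that $\E_t$ is convex and continuous on $L^2(\X,\Y)$. At the points where \eqref{eq:dk} holds we also put
\[
\St_t[u](x):=\sup\big\{|\d\h_t(F\circ u)|(x)\ :\ F:\Y\to\R^n\text{ is $1$-Lipschitz}\big\}.
\]
Notice that this is a pointwise supremum, so that $F$ is allowed to depend on $x$.
\begin{lemma}\label{le:S}
For $u\in L^2(\X,\Y)$ we have $\St_t[u]^2\leq\frac{e^{2K^-t}}{2t}\var_t[u]$ $\mm$-a.e. If $u\in W^{1,2}(\X,\Y)$ we also have $\St_t[u]\leq e^{-Kt}\h_t|\d u|$ $\mm$-a.e.
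\end{lemma}
\begin{proof}
We can assume $F(\bar y)=0$. The maps $F\circ u$ form a subset of the separable space $L^2(\X,\R^n)$, on which $f\mapsto\d\h_tf(x)$ is continuous. So the supremum can be restricted to a countable family that does not depend on $x$. For each $F$ in this family we apply \eqref{eq:rp} and \eqref{eq:be}, noticing that the variance of $F\circ u$ with respect to $\hk_t(x,\cdot)\mm$ is at most $\var_t[u](x)$ and that $|\d(F\circ u)|\leq|\d u|$.
\end{proof}

\begin{proposition}\label{prop:upper}
For every $u\in L^2(\X,\Y)$ and $t>0$ we have $\E_t(u)\leq e^{K^-t}\E(u)$.
\end{proposition}
\begin{proof}
We can assume that $\E(u)<\infty$ and, projecting onto large balls centered at $\bar y$, that $u$ is bounded. Put $\phi(t):=\int\var_t[u]\,\d\mm$. Then $\phi(t)\to0$ as $t\downarrow0$. Indeed, this is clear for maps with finitely many values, which are dense in $L^2(\X,\Y)$, and $\sqrt{\phi(t)}$ is $2$-Lipschitz in $u$.

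For fixed $x'$ the function $\frac12\sfd_\Y^2(u,u(x'))$ differs by a constant from an element of $W^{1,2}(\X)$. Hence, by Lemma \ref{le:reg} and \eqref{eq:Fx},
\[
\frac12\frac{\d}{\d t}\var_t[u](x')=\int\sum_i\lambda_i(x)\,F_x^i(u(x'))\,\d_x\hk_t(x,x')(v_i)\,\d\mm(x).
\]
The integrand is bounded by $|\d u|(x)\big(\sfd_\Y(u(x),\bar y)+\sfd_\Y(u(x'),\bar y)\big)|\d_x\hk_t(x,x')|$. By the Gaussian bounds this is integrable on $\X\times\X$, locally uniformly in $t>0$. We can thus integrate first in $x'$ and use \eqref{eq:dk} and Lemma \ref{le:S} to obtain
\[
\frac12\phi'(t)=\int\sum_i\lambda_i(x)\,\d\h_t(F^i_x\circ u)(x)(v_i)\,\d\mm(x)\leq\int|\d u|\,\St_t[u]\,\d\mm\leq2e^{-Kt}\E(u).
\]
The claim follows by integration in $t$.
\end{proof}

\subsection{The differential of barycenters}
In this section and in the next we fix $f_1,f_2\in W^{1,2}(\X,\Y)$ and bounded Lipschitz functions $\kappa_1,\kappa_2\geq0$ with $\inf\kappa_1>0$. We put $\kappa:=\kappa_1+\kappa_2$ and, for $w\in L^2(\X,\Y)$,
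\[
{\sf P}(w):=\frac12\sum_j\int\kappa_j\,\sfd_\Y^2(w,f_j)\,\d\mm,\qquad{\sf r}[w]:=\sum_j\big(\kappa_j|\d f_j|+|\d\kappa_j|\,\sfd_\Y(w,f_j)\big)\in L^2(\X).
\]
\begin{proposition}\label{prop:bar}
Let $u\in L^2(\X,\Y)$ and $t>0$. Consider the measures
\[
\mu_x:=u_*\big(\hk_t(x,\cdot)\mm\big)+t\sum_j\kappa_j(x)\,\delta_{f_j(x)}
\]
and let $b(x)$ be the minimizer of $\Phi_x(y):=\frac12\int\sfd_\Y^2(y,\cdot)\,\d\mu_x$. Then $b\in W^{1,2}(\X,\Y)$ and
\begin{equation}
\label{eq:bar}
(1+t\kappa)|\d b|\leq\St_t[u]+t\,{\sf r}[b]\qquad\mm\text{-a.e.}
\end{equation}
\end{proposition}
\begin{proof}
The function $\Phi_x$ is $(1+t\kappa(x))$-convex. Thus $\frac12\sfd_\Y^2(b(x),\bar y)\leq\Phi_x(\bar y)$, which is integrable in $x$. Also, differentiating $\Phi_x$ at the starting point of the geodesic from $y$ to $b(x)$ and recalling \eqref{eq:fv}, we get
\begin{equation}
\label{eq:bar1}
\int\la\log_yb(x),\log_y\cdot\,\ra\,\d\mu_x\geq(1+t\kappa(x))\,\sfd_\Y^2(y,b(x))\qquad\forall y\in\Y.
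\end{equation}
Fix $x$ and for $\xi\in T_{b(x)}\Y$ put $L_\xi:=\la\xi,\log_{b(x)}\cdot\,\ra$. The minimality of $b(x)$ gives $\int L_\xi\,\d\mu_x\leq0$. Combining this with \eqref{eq:bar1} at another point $x'$, with $y=b(x)$, we find
\begin{equation}
\label{eq:bar2}
(1+t\kappa(x'))\,\sfd_\Y^2(b(x),b(x'))\leq\int L_\xi\,\d(\mu_{x'}-\mu_x),\qquad\text{where }\xi:=\log_{b(x)}b(x').
\end{equation}
On the other hand, for any Lipschitz $L:\Y\to\R$ vanishing at $b(x)$ we have
\begin{equation}
\label{eq:bar3}
\begin{split}
\int L\,\d(\mu_{x'}-\mu_x)\leq{}&\h_t(L\circ u)(x')-\h_t(L\circ u)(x)\\
&+t\,\Lip(L)\sum_j\Big(\kappa_j(x')\,\sfd_\Y(f_j(x),f_j(x'))+|\kappa_j(x')-\kappa_j(x)|\,\sfd_\Y(b(x),f_j(x))\Big).
\end{split}
\end{equation}
For $x,x'$ in a given ball, the first line of the right hand side is at most $C\,\Lip(L)\,\sfd(x,x')$ with $C$ independent of $L$, because $|L\circ u-L(\bar y)|\leq\Lip(L)\,\sfd_\Y(u,\bar y)$. Since $\Lip(L_\xi)\leq|\xi|$, inequalities \eqref{eq:bar2} and \eqref{eq:bar3} show that $b$ locally satisfies \eqref{eq:haj} with $H\in L^2$. Hence $b\in W^{1,2}_{loc}(\X,\Y)$.

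Now let $x$ be regular for $b,f_j,\kappa_j$ and such that \eqref{eq:dk} holds, and let $v_i,\lambda_i,F_x$ be associated with the map $b$. Since $x$ is a density point of its chart, for each $i$ we can choose points $x'=x+sv_i+o(s)$ in the chart as $s\downarrow0$. Then $\xi/s\to\d b_x(v_i)$, so by \eqref{eq:lipcone} the Lipschitz constant of $L_{\xi/s}-\lambda_iF^i_x$ tends to $0$. By \eqref{eq:bar3} the integral of this difference with respect to $\mu_{x'}-\mu_x$ is $o(s)$. Dividing \eqref{eq:bar2} by $s^2$ and applying \eqref{eq:bar3} to $L=F^i_x$ we thus get
\[
(1+t\kappa)\lambda_i^2\leq\lambda_i\Big(\d\h_t(F_x^i\circ u)(v_i)+t\sum_j\big(\kappa_j\,\md_x(f_j)(v_i)+|\d\kappa_j(v_i)|\,\sfd_\Y(b,f_j)\big)\Big)\qquad\text{at }x.
\]
Divide by $\lambda_i$, when this is not zero, and take the Euclidean norm in the index $i$. Since $F_x$ is $1$-Lipschitz, we obtain \eqref{eq:bar}. Its right hand side is in $L^2(\X)$ by Lemma \ref{le:S}, so $b\in W^{1,2}(\X,\Y)$.
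\end{proof}

\subsection{The global and the local inequality}
\begin{proposition}\label{prop:kato}
Let $w$ be the minimizer of $\E+{\sf P}$ on $L^2(\X,\Y)$. Then $\en:=|\d w|$ belongs to $W^{1,2}(\X)$ and
\begin{equation}
\label{eq:katog}
\int\la\d\en,\d\psi\ra+(K+\kappa)\,\en\,\psi\,\d\mm\leq\int{\sf r}[w]\,\psi\,\d\mm\qquad\forall\psi\in W^{1,2}(\X),\ \psi\geq0.
\end{equation}
\end{proposition}
\begin{proof}\ \\
\noindent\emph{Step 1: the problem at positive time.} For $t\in(0,1)$ let $w_t$ be the minimizer of $\E_t+{\sf P}$, and let $\mu_x,b$ be as in Proposition \ref{prop:bar} with $u:=w_t$. We differentiate $\E_t+{\sf P}$ at the starting point of the geodesic from $w_t$ to $b$. By \eqref{eq:quad} the two endpoints in the double integral defining $\E_t$ contribute separately at first order. Thus by \eqref{eq:fv}, the symmetry of $\hk_t$ and \eqref{eq:bar1}, the derivative is
\[
-\frac1t\iint\la\log_{w_t(x)}b(x),\log_{w_t(x)}\cdot\,\ra\,\d\mu_x\,\d\mm(x)\leq-\frac1t\sfd_{L^2}^2(w_t,b).
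\]
By minimality it is non-negative, so $w_t=b$. Hence $w_t\in W^{1,2}(\X,\Y)$ and $\en_t:=|\d w_t|$ satisfies
\begin{equation}
\label{eq:disc}
(1+t\kappa)\en_t\leq\St_t[w_t]+t\,{\sf r}[w_t].
\end{equation}
\noindent\emph{Step 2: convergence.} Proposition \ref{prop:upper} gives
\[
(\E_t+{\sf P})(w_t)\leq(\E_t+{\sf P})(w)\leq(\E+{\sf P})(w)+O(t).
\]
In particular $\E_t(w_t)$ and $\|{\sf r}[w_t]\|_{L^2}$ are bounded. Then \eqref{eq:disc} and the first bound in Lemma \ref{le:S} give $\E(w_t)\leq\E_t(w_t)+O(t)$. So $(w_t)$ is a minimizing family for $\E+{\sf P}$ as $t\downarrow0$. By \eqref{eq:strong} we get $w_t\to w$ in $L^2(\X,\Y)$, hence $\E(w_t)\to\E(w)$, and Corollary \ref{cor:clos} yields $\en_t\to\en$ in $L^2(\X)$.

\noindent\emph{Step 3: conclusion.} By \eqref{eq:disc} and the second bound in Lemma \ref{le:S}, for non-negative $\psi\in D(\Delta)$ we have
\[
\int\en_t\Big(\frac{\psi-e^{-Kt}\h_t\psi}t+\kappa\psi\Big)\d\mm\leq\int{\sf r}[w_t]\,\psi\,\d\mm.
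\]
Letting $t\downarrow0$ we get $\int\en(-\Delta\psi+(K+\kappa)\psi)\,\d\mm\leq\int{\sf r}[w]\psi\,\d\mm$. The choice $\psi:=\h_{2s}\en$ bounds $\int|\d\h_s\en|^2\,\d\mm$ uniformly in $s>0$, so $\en\in W^{1,2}(\X)$. For general $\psi$ we obtain \eqref{eq:katog} by approximation with $\h_s\psi$.
\end{proof}
For $\tau>0$ and $u\in L^2(\X,\Y)$ we denote by $\J_\tau u$ the minimizer of $\E+\frac1{2\tau}\sfd_{L^2}^2(\cdot,u)$. For $\tau K>-1$ we put $\Res_\tau:=(1+\tau K-\tau\Delta)^{-1}$, so that $(1+\tau K)\Res_\tau$ is a symmetric Markov operator.
\begin{corollary}[Domination of resolvents]\label{cor:dom}
If $u\in W^{1,2}(\X,\Y)$ and $\tau K>-1$, then $|\d\J_\tau u|\leq\Res_\tau|\d u|$ $\mm$-a.e.
\end{corollary}
\begin{proof}
Take $f_1=u$, $\kappa_1=\tau^{-1}$ and $\kappa_2=0$, and test \eqref{eq:katog} with $\Res_\tau\psi$ for arbitrary non-negative $\psi\in L^2(\X)$.
\end{proof}
We say that $u$ is a \emph{local minimizer} of an integral functional in $\Omega$ if for every compact $A\subset\Omega$ it minimizes the integral over $A$ among the maps of the same local Sobolev class that are equal to $u$ a.e.\ outside $A$.
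\begin{theorem}[Kato's inequality]\label{thm:kato}
Let $u,f\in W^{1,2}_{loc}(\Omega,\Y)$ and $\tau>0$. Assume that $u$ is a local minimizer of $\int\frac12|\d u|^2+\frac1{2\tau}\sfd_\Y^2(u,f)\,\d\mm$. Then $|\d u|\in W^{1,2}_{loc}(\Omega)$ and
\begin{equation}
\label{eq:kato}
\Delta|\d u|\geq K|\d u|+\frac{|\d u|-|\d f|}\tau\qquad\text{weakly in }\Omega.
\end{equation}
\end{theorem}
\begin{proof}
Fix an open set $U\subset\subset\Omega$. Replacing $u,f$ with $\G^{\bar y,u}_\eta,\G^{\bar y,f}_\eta$, where $\eta$ is a Lipschitz cut-off equal to $1$ near $\bar U$, we can assume that $u,f\in W^{1,2}(\X,\Y)$. Then $u$ is the unique minimizer of $\F:=\E+\frac1{2\tau}\sfd^2_{L^2}(\cdot,f)$ among the maps equal to $u$ outside $\bar U$.

Put $\chi:=\min\{1,\sfd(\cdot,U)\}$, and let $w_k$ and $m_k$ be the minimizer and the minimum of $\F+\frac k2\int\chi\,\sfd_\Y^2(\cdot,u)\,\d\mm$. The sequence $(m_k)$ is non-decreasing and bounded by $\F(u)$, and \eqref{eq:strong} gives $\frac1{2\tau}\sfd_{L^2}^2(w_k,w_l)\leq m_l-m_k$ for $l>k$. So $(w_k)$ converges. Its limit $w$ is equal to $u$ outside $\bar U$ and satisfies $\F(w)\leq\lims_k\F(w_k)\leq\F(u)$. Therefore $w=u$ and $\lims_k\E(w_k)\leq\E(u)$, whence $|\d w_k|\to|\d u|$ in $L^2(\X)$.

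Since $\chi=0$ on $U$, Proposition \ref{prop:kato} shows that $|\d w_k|$ satisfies \eqref{eq:kato} in $U$. Testing with $\eta^2|\d w_k|$, where $\eta$ is now a Lipschitz cut-off in $U$, we see that $(|\d w_k|)$ is bounded in $W^{1,2}_{loc}(U)$, and we can pass to the limit.
\end{proof}

\section{The Bochner-Eells-Sampson inequality for non-harmonic maps}

This section is not needed for the next one. Let $\mathcal E:L^2(\Omega,\Y)\to[0,\infty]$ be equal to $\frac12\int_\Omega|\d u|^2\,\d\mm$ either on $W^{1,2}(\Omega,\Y)$ or on the set of $u\in W^{1,2}(\Omega,\Y)$ with $\sfd_\Y(u,\bar u)\in W^{1,2}_0(\Omega)$, for a given $\bar u\in W^{1,2}(\Omega,\Y)$, and to $+\infty$ elsewhere. In both cases $\mathcal E$ is convex and lower semicontinuous, and its domain is stable under compactly supported Sobolev perturbations, see \cite[Sections 5, 6]{GT}. In this section $\J_\tau u$ is the minimizer of $\mathcal E+\frac1{2\tau}\sfd_{L^2}^2(\cdot,u)$, so that Theorem \ref{thm:kato} applies to it, with $f=u$, whenever $\mathcal E(u)<\infty$.

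We recall from \cite{AGS08}, \cite{Bac} that $\J_\tau$ is $1$-Lipschitz, that the slope $|\partial\mathcal E|(u):=\sup_{w\neq u}\frac{(\mathcal E(u)-\mathcal E(w))^+}{\sfd_{L^2}(u,w)}$ is lower semicontinuous and that
\begin{equation}
\label{eq:res}
\tau|\partial\mathcal E|^2(\J_\tau u)\leq\tau^{-1}\sfd_{L^2}^2(u,\J_\tau u)\leq\mathcal E(u)-\mathcal E(\J_\tau u).
\end{equation}

\subsection{Maps with square integrable Laplacian}
Following \cite{GN}, we say that $u\in D(\Delta)$ if $\mathcal E(u)$ and $|\partial\mathcal E|(u)$ are finite. The tangent cone of $L^2(\Omega,\Y)$ at $u$ embeds isometrically, by dominated convergence, in the space of square integrable sections $x\mapsto\xi(x)\in T_{u(x)}\Y$. By the results of \cite{GN} on convex functionals on $\CAT(0)$ spaces, for $u\in D(\Delta)$ this cone contains a unique element $\Delta u$ such that
\begin{equation}
\label{eq:lap}
\|\Delta u\|_{L^2}=|\partial\mathcal E|(u),\qquad\mathcal E(w)\geq\mathcal E(u)-\int_\Omega\la\Delta u,\log_uw\ra\,\d\mm\quad\forall w\in L^2(\Omega,\Y).
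\end{equation}

\begin{theorem}[Bochner-Eells-Sampson inequality]\label{thm:bes}
Let $(\X,\sfd,\mm)$ be an $\RCD(K,N)$ space, $\Omega\subset\X$ open, $\Y$ a complete $\CAT(0)$ space and $u\in D(\Delta)$. Then $|\d u|\in W^{1,2}_{loc}(\Omega)$, and for every Lipschitz $\varphi\geq0$ with compact support in $\Omega$ we have
\begin{equation}
\label{eq:bes}
-\frac12\int\la\d|\d u|^2,\d\varphi\ra\,\d\mm\geq\int\varphi\Big(\big|\d|\d u|\big|^2+K|\d u|^2-|\Delta u|^2\Big)-\la\d u(\nabla\varphi),\Delta u\ra\,\d\mm.
\end{equation}
\end{theorem}
\begin{proof}
Put $w_\tau:=\J_\tau u$, $\xi_\tau:=\tau^{-1}\log_uw_\tau$, $\en:=|\d u|$ and $\en_\tau:=|\d w_\tau|$. By \eqref{eq:res} and Corollary \ref{cor:clos}, as $\tau\downarrow0$ we have $w_\tau\to u$ and $\en_\tau\to\en$ in $L^2$, and $\limi_{\tau\downarrow0}\|\xi_\tau\|_{L^2}\geq\|\Delta u\|_{L^2}$. Also, \eqref{eq:res} and \eqref{eq:lap} give $\|\xi_\tau\|_{L^2}^2\leq\int\la\Delta u,\xi_\tau\ra\,\d\mm$. Hence
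\[
\int\sfd_u^2(\xi_\tau,\Delta u)\,\d\mm\leq\|\Delta u\|_{L^2}^2-\|\xi_\tau\|_{L^2}^2,
\]
and therefore $\xi_\tau\to\Delta u$ in $L^2$.

Apply \eqref{eq:lap} to $w:=\G^{u,w_\tau}_{s\varphi}$, for which $\log_uw=s\tau\varphi\,\xi_\tau$, and let $s\downarrow0$. Corollary \ref{cor:fv} with $a\equiv1$ gives
\[
\frac1\tau\int\varphi\,\en(\en-\en_\tau)\,\d\mm\leq\int\varphi\la\Delta u,\xi_\tau\ra+\la\d u(\nabla\varphi),\xi_\tau\ra\,\d\mm.
\]
On the other hand, testing \eqref{eq:kato} for $w_\tau$ with $\varphi\en_\tau$ we get
\[
\int\varphi\big(|\d\en_\tau|^2+K\en_\tau^2\big)+\en_\tau\la\d\en_\tau,\d\varphi\ra\,\d\mm\leq\frac1\tau\int\varphi\,\en_\tau(\en-\en_\tau)\,\d\mm\leq\frac1\tau\int\varphi\,\en(\en-\en_\tau)\,\d\mm.
\]
We combine these two inequalities. The choice $\varphi=\eta^2$ shows that $(\en_\tau)$ is bounded in $W^{1,2}_{loc}(\Omega)$, so it converges weakly to $\en$ in this space. Then \eqref{eq:bes} follows by letting $\tau\downarrow0$.
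\end{proof}

\subsection{The harmonic map heat flow}
Let $\mathcal E(u_0)<\infty$. By \cite{Mayer} the maps $u^\tau_t:=\J_\tau^{\lceil t/\tau\rceil}u_0$ converge in $L^2(\Omega,\Y)$, as $\tau\downarrow0$, to the gradient flow $u_t$ of $\mathcal E$. This is the harmonic map heat flow starting from $u_0$.
\begin{theorem}[Bakry-\'Emery estimate]\label{thm:flow}
For every good cut-off $\psi$ supported in $\Omega$ and all $0\leq s<t$ we have
\begin{equation}
\label{eq:par}
\int\psi\big(|\d u_t|-|\d u_s|\big)\,\d\mm\leq\int_s^t\!\!\int(\Delta\psi-K\psi)|\d u_\sigma|\,\d\mm\,\d\sigma.
\end{equation}
If $\Omega=\X$, then $|\d u_t|\leq e^{-Kt}\h_t|\d u_0|$ $\mm$-a.e.\ for every $t>0$.
\end{theorem}
\begin{proof}
The distances between consecutive iterates of $\J_\tau$ do not increase, so \eqref{eq:res} gives $t|\partial\mathcal E|^2(u_t^\tau)\leq\mathcal E(u_0)$. Since $\mathcal E(u^\tau_t)\leq\mathcal E(u_t)+|\partial\mathcal E|(u^\tau_t)\,\sfd_{L^2}(u^\tau_t,u_t)$, Corollary \ref{cor:clos} shows that $|\d u^\tau_t|\to|\d u_t|$ in $L^2(\Omega)$ for every $t$, with uniformly bounded norms. Then \eqref{eq:par} follows by adding up \eqref{eq:kato} over the time steps and letting $\tau\downarrow0$. If $\Omega=\X$, Corollary \ref{cor:dom} gives $|\d u^\tau_t|\leq\Res_\tau^{\lceil t/\tau\rceil}|\d u_0|$, and the right hand side converges to $e^{-Kt}\h_t|\d u_0|$ in $L^2(\X)$.
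\end{proof}

\section{Regularity of $p$-harmonic maps}

From now on $p\in(1,\infty)$ is fixed, and $\J_\tau$ is again the resolvent of $\E$ on the whole $\X$.
\begin{definition}[$p$-harmonic maps]
A map $u\in W^{1,p}_{loc}(\Omega,\Y)$ is $p$-harmonic if it is a local minimizer of $\int|\d u|^p\,\d\mm$.
\end{definition}

\subsection{The estimate for non-degenerate integrands}
For $\eps\in(0,1)$ we put
\[
a_\eps(s):=\min\{\max\{s,\eps\},\eps^{-1}\}^{p-2},\qquad\Psi_\eps(s):=\int_0^s\sigma a_\eps(\sigma)\,\d\sigma.
\]
The function $a_\eps$ is Lipschitz, bounded and bounded away from zero. Except at two points we have $\Psi_\eps''/a_\eps\in\{1,p-1\}$, and thus
\begin{equation}
\label{eq:psi}
\min\{2,p\}\Psi_\eps(s)\leq s^2a_\eps(s)\leq\max\{2,p\}\Psi_\eps(s).
\end{equation}
We first study minimizers defined on the whole $\X$, where a penalization takes the place of the boundary condition.
\begin{proposition}\label{prop:nondeg}
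Assume that $\Y$ is bounded. Let $f\in L^2(\X,\Y)$, let $\kappa\geq0$ be a bounded Borel function vanishing on $B:=B_r(x)$ and let $u\in W^{1,2}(\X,\Y)$ be a minimizer of
\[
\int\Psi_\eps(|\d u|)+\frac\kappa2\,\sfd_\Y^2(u,f)\,\d\mm.
\]
Then $z:=\sqrt{\Psi_\eps(|\d u|)}$ belongs to $W^{1,2}(\X)$ and
\begin{equation}
\label{eq:nondeg}
\esssup_{B_{r/2}(x)}z^2+r^2\fint_{B_{r/2}(x)}|\d z|^2\,\d\mm\leq C(p,N,K^-r^2)\fint_Bz^2\,\d\mm.
\end{equation}
\end{proposition}
\begin{proof}
We write $a,\Psi$ for $a_\eps,\Psi_\eps$ and, for small $\tau>0$,
\[
\en:=|\d u|,\qquad w_\tau:=\J_\tau u,\qquad\en_\tau:=|\d w_\tau|,\qquad\delta_\tau:=\sfd_\Y(u,w_\tau).
\]
We compare $u$ with $\G^{u,w_\tau}_{s\varphi}$ and use Corollary \ref{cor:fv}. For $\varphi\equiv1$ and for every non-negative $\varphi\in W^{1,2}\cap L^\infty(\X)$ this gives
\begin{equation}
\label{eq:vi}
\int\varphi\,\Psi'(\en)(\en-\en_\tau)\,\d\mm\leq\int a(\en)\la\omega_{u,w_\tau},\d\varphi\ra+\varphi\,\kappa\,\sfd_\Y(u,f)\,\delta_\tau\,\d\mm.
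\end{equation}

\noindent\emph{Step 1: $\|\delta_\tau\|_{L^2}=O(\tau)$ and $\en\in W^{1,2}(\X)$.} In this step constants may depend on everything except $\tau$. Choose $c>0$ so that the Lipschitz function $\zeta(s):=\Psi'(s)-cs$ is non-decreasing, and thus non-negative. The operator $T:=(1+\tau K)\Res_\tau$ is symmetric and Markov, hence, denoting its kernel by the same letter,
\[
\int\zeta(\en)(\en-T\en)\,\d\mm=\frac12\iint\big(\zeta(\en(y))-\zeta(\en(y'))\big)\big(\en(y)-\en(y')\big)T(y,y')\,\d\mm(y)\,\d\mm(y')\geq0.
\]
By Corollary \ref{cor:dom} we deduce that $\int\zeta(\en)(\en-\en_\tau)\,\d\mm\geq\int\zeta(\en)(\en-\Res_\tau\en)\,\d\mm\geq-C\tau$. Then \eqref{eq:vi} with $\varphi\equiv1$ gives
\begin{equation}
\label{eq:apriori}
c\int\en(\en-\en_\tau)\,\d\mm\leq C\big(\tau+\|\delta_\tau\|_{L^2}\big).
\end{equation}
By the minimality of $w_\tau$ we also have
\[
\int\en(\en-\en_\tau)\,\d\mm\geq\E(u)-\E(w_\tau)\geq\frac1{2\tau}\|\delta_\tau\|_{L^2}^2,
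\]
and therefore $\|\delta_\tau\|_{L^2}\leq C\tau$. Going back to \eqref{eq:apriori} and using Corollary \ref{cor:dom} again we get $\int\en(\en-\Res_\tau\en)\,\d\mm\leq C\tau$. By the spectral theorem this means that $\en\in W^{1,2}(\X)$. Since $\sqrt\Psi$ is Lipschitz by \eqref{eq:psi}, we have $z\in W^{1,2}(\X)$ as well.

\noindent\emph{Step 2: the error term.} Write $\omega_{u,w_\tau}=\tau\,\en\,\vartheta_\tau$ with $|\vartheta_\tau|\leq\delta_\tau/\tau$. By Step 1, along some sequence $\tau\downarrow0$, which we fix, the $1$-forms $\vartheta_\tau$ converge weakly in $L^2$ to some $\vartheta$. Put $\iota:=(p-2)\nchi_{\{\eps<\en<1/\eps\}}$, so that by the chain rule
\[
\en\,\d\log a(\en)=\iota\,\d\en,\qquad\d\Psi'(\en)=(1+\iota)a(\en)\,\d\en.
\]
We claim that
\begin{equation}
\label{eq:ball}
|\vartheta|^2\leq-\iota\la\vartheta,\d\en\ra\qquad\mm\text{-a.e.\ on }B.
\end{equation}
Let $\psi$ be a good cut-off supported in $B$. By Step 1 we can take $\varphi:=\psi/a(\en)$ in \eqref{eq:vi}, and we get
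\[
\int\psi\,\en(\en-\en_\tau)\,\d\mm\leq\int\la\omega_{u,w_\tau},\d\psi\ra-\tau\psi\,\iota\la\vartheta_\tau,\d\en\ra\,\d\mm.
\]
Next we use the minimality of $w_\tau$, comparing it with $\G^{w_\tau,u}_{s\psi}$. The distance of this map from $u$ is $(1-s\psi)\delta_\tau$, so Corollary \ref{cor:fv} gives
\[
\int\psi\,\en_\tau(\en_\tau-\en)+\psi\frac{\delta_\tau^2}\tau\,\d\mm\leq\int\la\omega_{w_\tau,u},\d\psi\ra\,\d\mm.
\]
Add the two inequalities, drop the term $\psi(\en-\en_\tau)^2\geq0$, use \eqref{eq:omsum} and divide by $\tau$:
\[
\int\psi|\vartheta_\tau|^2\,\d\mm\leq\int\psi\frac{\delta_\tau^2}{\tau^2}\,\d\mm\leq\frac1{2\tau}\int\delta_\tau^2\,\Delta\psi\,\d\mm-\int\psi\,\iota\la\vartheta_\tau,\d\en\ra\,\d\mm.
\]
The first term on the right is $O(\tau)$ by Step 1. In the limit we obtain $\int\psi(|\vartheta|^2+\iota\la\vartheta,\d\en\ra)\,\d\mm\leq0$, and \eqref{eq:ball} follows because $\psi$ is arbitrary.

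From \eqref{eq:ball} we get $|\vartheta|\leq|p-2||\d\en|$ on $B$, and also $\la\vartheta,\d\en\ra\leq0$ if $p\geq2$. For $p<2$ we have $|p-2|<1$. Thus in all cases
\begin{equation}
\label{eq:ell}
\la\d\en-\vartheta,\d\en\ra\geq0,\qquad|\d\en-\vartheta|\leq(1+|p-2|)|\d\en|\qquad\mm\text{-a.e.\ on }B.
\end{equation}

\noindent\emph{Step 3: iteration.} Let $\eta,\beta,M$ be as in Lemma \ref{le:moser} and put $\varphi:=\eta^2z_M^\beta$. The function $z_M^\beta$ is a non-decreasing Lipschitz function of $\en$ which is constant for large values of $\en$. Hence $\varphi\in W^{1,2}\cap L^\infty(\X)$, $\varphi\Psi'(\en)\in W^{1,2}(\X)$ and $\Psi'(\en)|\d\varphi|\in L^2(\X)$. By \eqref{eq:vi} and Corollary \ref{cor:dom},
\[
\int\varphi\,\Psi'(\en)\frac{\en-\Res_\tau\en}\tau\,\d\mm\leq\int\Psi'(\en)\la\vartheta_\tau,\d\varphi\ra\,\d\mm.
\]
By the spectral theorem the left hand side converges to $\int\la\d(\varphi\Psi'(\en)),\d\en\ra+K\varphi\,\en\Psi'(\en)\,\d\mm$. Therefore
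\[
\int\varphi(1+\iota)a(\en)|\d\en|^2+\Psi'(\en)\la\d\en-\vartheta,\d\varphi\ra+K\varphi\,\en^2a(\en)\,\d\mm\leq0.
\]
We have $\d\varphi=\eta^2\d(z_M^\beta)+2\eta z_M^\beta\,\d\eta$. The first addend is a non-negative multiple of $\d\en$, so by \eqref{eq:ell} it can be discarded. Since $1+\iota\geq\min\{1,p-1\}$, the second bound in \eqref{eq:ell} and Young's inequality give
\[
\int\eta^2z_M^\beta\,a(\en)|\d\en|^2\,\d\mm\leq C(p)\int\big(|\d\eta|^2+K^-\eta^2\big)z_M^\beta\,\en^2a(\en)\,\d\mm.
\]
By \eqref{eq:psi} we have $|\d z|^2\leq C(p)a(\en)|\d\en|^2$ and $\en^2a(\en)\leq C(p)z^2$. So \eqref{eq:moser} holds with $q=2$ and $C_0=C(p)(1+K^-r^2)$. Lemma \ref{le:moser} bounds the first term in \eqref{eq:nondeg}, and the case $\beta=0$ bounds the second.
\end{proof}

\subsection{The Lipschitz estimate}
To reduce to bounded targets we need a preliminary estimate.
\begin{lemma}[Caccioppoli inequality and local boundedness]\label{le:cacc}
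Let $u:\Omega\to\Y$ be $p$-harmonic and put $\rho:=\sfd_\Y(u,\bar y)$. Then $\rho\in L^\infty_{loc}(\Omega)$, and for every Lipschitz $\eta\geq0$ with compact support in $\Omega$ we have
\[
\int\eta^p|\d u|^p\,\d\mm\leq p^p\int\rho^p|\d\eta|^p\,\d\mm.
\]
\end{lemma}
\begin{proof}
Put $\en:=|\d u|$ and $\varphi:=\eta^p\rho_M^\beta$ with $\beta\geq0$, $M>1$. For small $s>0$ the map $\G^{u,\bar y}_{s\varphi}$ belongs to $W^{1,p}_{loc}(\Omega,\Y)$. This follows from \eqref{eq:intsob}, because $\min\{\rho(x),\rho(x')\}\leq M$ whenever $\rho_M(x)\neq\rho_M(x')$. Since $\omega_{u,\bar y}=-\rho\,\d\rho$ and $\omega_{\bar y,u}=0$, Lemma \ref{le:int} gives
\[
|\d\G^{u,\bar y}_{s\varphi}|^2\leq A_s:=(1-s\varphi)^2\en^2-2s(1-s\varphi)\rho\la\d\rho,\d\varphi\ra+s^2\rho^2|\d\varphi|^2.
\]
From $|\d\rho|\leq\en$ we get $|\sqrt{A_s}-\en|\leq s(\varphi\en+\rho|\d\varphi|)$, and the last factor is in $L^p$. We can thus differentiate $\int(A_s^{p/2}-\en^p)\,\d\mm$ at $s=0$ under the integral sign, and minimality yields
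\[
\int\varphi\,\en^p\,\d\mm\leq-\int_{\{\en>0\}}\en^{p-2}\rho\la\d\rho,\d\varphi\ra\,\d\mm\leq p\int\eta^{p-1}\rho_M^\beta\,\en^{p-1}\rho\,|\d\eta|\,\d\mm.
\]
By H\"older's inequality, $\int\eta^p\rho_M^\beta\en^p\,\d\mm\leq p^p\int\rho_M^\beta\rho^p|\d\eta|^p\,\d\mm$. For $\beta=0$ this is the stated inequality, and local boundedness follows from Lemma \ref{le:moser} with $q=p$.
\end{proof}

We can now prove our main result.
\begin{theorem}[Lipschitz regularity of $p$-harmonic maps]\label{thm:main}
Let $(\X,\sfd,\mm)$ be an $\RCD(K,N)$ space with $K\in\R$ and $N\in[1,\infty)$, $\Omega\subset\X$ open, $\Y$ a complete $\CAT(0)$ space and $p\in(1,\infty)$. Then every $p$-harmonic map $u:\Omega\to\Y$ has a locally Lipschitz representative, and $|\d u|^{p/2}\in W^{1,2}_{loc}(\Omega)$. Moreover, if $B_{2R}(x_0)\subset\Omega$ then
\begin{equation}
\label{eq:main}
\Lip(u|_{B_R(x_0)})\leq\frac{C(p,N,K^-R^2)}R\inf_{y\in\Y}\Big(\fint_{B_{2R}(x_0)}\sfd_\Y^p(u,y)\,\d\mm\Big)^{\frac1p}.
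\end{equation}
\end{theorem}
\begin{proof}
Let $\bar y\in\Y$ be arbitrary and put $\rho:=\sfd_\Y(u,\bar y)$. Fix $x$ and $r$ with $B_{4r}(x)\subset\subset\Omega$, and put $B:=B_r(x)$ and $B':=B_{r/2}(x)$. We are going to prove that
\begin{equation}
\label{eq:goal}
|\d u|^{p/2}\in W^{1,2}(B')\qquad\text{and}\qquad\esssup_{B'}|\d u|^p\leq\frac{C(p,N,K^-r^2)}{r^p\,\mm(B)}\int_{B_{4r}(x)}\rho^p\,\d\mm.
\end{equation}
If $\bar B=\X$, constant maps are admissible competitors and there is nothing to prove. So we assume that $\mm(\X\setminus B)>0$.

\noindent\emph{Step 1: the boundary datum.} Let $\eta:\X\to[0,1]$ be $r^{-1}$-Lipschitz, equal to $1$ on $B_{2r}(x)$ and to $0$ outside $B_{3r}(x)$. Put $f:=\G^{\bar y,u}_\eta\in W^{1,p}(\X,\Y)$. By Lemmas \ref{le:int} and \ref{le:cacc},
\begin{equation}
\label{eq:I}
I:=\frac1p\int|\d f|^p\,\d\mm\leq\frac{C(p)}{r^p}\int_{B_{4r}(x)}\rho^p\,\d\mm.
\end{equation}
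Since $f=u$ near $\bar B$, the map $f$ minimizes $\int|\d w|^p\,\d\mm$ among the maps $w\in W^{1,p}(\X,\Y)$ equal to $f$ outside $B$. Also, $f$ is bounded by Lemma \ref{le:cacc}. Replacing $\Y$ with a closed ball centered at $\bar y$ which contains its values, we assume from now on that $\Y$ is bounded.

We approximate $f$ by Lipschitz truncation, as in \cite{AF84}. Let $H\in L^p$ be the multiple of a maximal function of $|\d f|$ for which $f$ satisfies \eqref{eq:haj} on $B_{5r}(x)$. It is bounded outside $B_{4r}(x)$, and $f$ is $2j$-Lipschitz on $\{H\leq j\}\cap B_{5r}(x)$, up to a negligible set. Since $B_{5r}(x)$ is a doubling metric space and $\Y$ is $\CAT(0)$, this restriction has a $Cj$-Lipschitz extension to $B_{5r}(x)$, with $C$ independent of $j$, by \cite{LSch}. For $j$ large we extend it further by $\bar y$ and obtain a Lipschitz map $f_j:\X\to\Y$. As $j^p\mm(\{H>j\})\to0$, we have
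\[
f_j\to f\quad\text{in }L^2(\X,\Y),\qquad\frac1p\int|\d f_j|^p\,\d\mm\to I.
\]
Each $|\d f_j|$ is bounded and has bounded support, so we can choose $\eps_j\downarrow0$ such that $\int\Psi_{\eps_j}(|\d f_j|)\,\d\mm\to I$.

\noindent\emph{Step 2: the approximating minimizers.} Consider on $L^2(\X,\Y)$ the functional
\[
w\mapsto\int\Psi_{\eps_j}(|\d w|)\,\d\mm+\frac j2\int_{\X\setminus B}\sfd_\Y^2(w,f_j)\,\d\mm,
\]
equal to $+\infty$ outside $W^{1,2}(\X,\Y)$. It is convex by Lemma \ref{le:int} and lower semicontinuous by Corollary \ref{cor:clos}, and it has bounded sublevels because $\Y$ is bounded. Let $w_j$ be a minimizer and put $\en_j:=|\d w_j|$. Comparing with $f_j$ we get
\begin{equation}
\label{eq:wj}
\lims_{j\to\infty}\int\Psi_{\eps_j}(\en_j)\,\d\mm\leq I,\qquad\lim_{j\to\infty}\int_{\X\setminus B}\sfd_\Y^2(w_j,f)\,\d\mm=0.
\end{equation}
For $\Lambda\geq1$ let $\Phi_\Lambda(s):=\int_0^s\min\{\sigma^{p-1},\Lambda\sigma\}\,\d\sigma$. These functions are convex and increase to $s^p/p$ as $\Lambda\to\infty$. For each $\Lambda$ we have $\Phi_\Lambda\leq\Psi_{\eps_j}$ for all large $j$. Hence $(\en_j)$ is bounded in $L^q_{loc}(\X)$ for $q:=\min\{p,2\}$, and up to a subsequence it converges weakly to some $G$. By convexity $\int\Phi_\Lambda(G)\,\d\mm\leq I$ for every $\Lambda$, that is
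\begin{equation}
\label{eq:G}
\int G^p\,\d\mm\leq\int|\d f|^p\,\d\mm.
\end{equation}
By Proposition \ref{prop:nondeg} the functions $\sqrt{\Psi_{\eps_j}(\en_j)}$ are bounded in $L^\infty\cap W^{1,2}(B')$, so by Rellich's theorem a subsequence converges a.e.\ on $B'$. Since $\Psi_{\eps_j}(s)\to s^p/p$ locally uniformly, $(\en_j)$ is uniformly bounded and converges a.e.\ on $B'$, necessarily to $G$. Passing to the limit in \eqref{eq:nondeg} we obtain
\begin{equation}
\label{eq:Gb}
G^{p/2}\in W^{1,2}(B'),\qquad\esssup_{B'}G^p\leq C(p,N,K^-r^2)\frac I{\mm(B)}.
\end{equation}

\noindent\emph{Step 3: identification of the limit.} We show that $G=|\d f|$. Since $\Y$ need not be locally compact, we pass to the limit through convex hulls. Let $\mathcal C_k$ be the convex hull of $\{w_j:j\geq k\}$ in $L^2(\X,\Y)$. These sets are bounded by \eqref{eq:wj}, so their closures have a common point $w$, and we can pick $w_k'\in\mathcal C_k$ converging to $w$. By \eqref{eq:wj} and the convexity of $\int_{\X\setminus B}\sfd_\Y^2(\cdot,f)\,\d\mm$ we have $w=f$ outside $B$.

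By Lemma \ref{le:int}, the maps whose energy density is bounded by a convex combination of $\{\en_j:j\geq k\}$ form a convex set. Hence $|\d w'_k|\leq G_k$ for some such combination $G_k$. Since $G_k\weakto G$ in $L^q_{loc}$, Corollary \ref{cor:clos} gives $|\d w|\leq G$. In particular $w\in W^{1,p}(\X,\Y)$ by \eqref{eq:G}.

The map $m:=\G^{f,w}_{1/2}$ is a competitor for $f$ and satisfies $|\d m|\leq\frac12(|\d f|+G)$. Thus by \eqref{eq:G}
\[
\||\d f|\|_{L^p}\leq\||\d m|\|_{L^p}\leq\tfrac12\big\||\d f|+G\big\|_{L^p}\leq\tfrac12\||\d f|\|_{L^p}+\tfrac12\|G\|_{L^p}\leq\||\d f|\|_{L^p},
\]
and the strict convexity of $L^p$ forces $G=|\d f|$. Since $f=u$ on $B'$, \eqref{eq:goal} follows from \eqref{eq:Gb} and \eqref{eq:I}.

\noindent\emph{Step 4: conclusion.} Apply \eqref{eq:goal} with $r:=R/10$ at every $x\in B_{3R/2}(x_0)$. By the doubling property we get
\[
|\d u|\leq L:=\frac CR\Big(\fint_{B_{2R}(x_0)}\rho^p\,\d\mm\Big)^{\frac1p}\qquad\mm\text{-a.e.\ on }B_{3R/2}(x_0).
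\]
By \eqref{eq:haj}, $u$ has a representative which is locally $CL$-Lipschitz on this ball. Any two points of $B_R(x_0)$ are joined inside $B_{3R/2}(x_0)$ by a curve whose length is at most twice their distance: take a geodesic if the distance is less than $R$, and pass through $x_0$ otherwise. Since $\bar y$ was arbitrary, \eqref{eq:main} follows.
\end{proof}

\begin{corollary}[Liouville theorem]\label{cor:liou}
Let $\X$ be an $\RCD(0,N)$ space, $\Y$ a complete $\CAT(0)$ space and $u:\X\to\Y$ a $p$-harmonic map for some $p\in(1,\infty)$. If for some $x_0\in\X$ and $y\in\Y$ we have
\[
\limi_{R\to\infty}\frac1{R^p}\fint_{B_R(x_0)}\sfd_\Y^p(u,y)\,\d\mm=0,
\]
then $u$ is constant. In particular this holds if $u$ has sublinear growth.
\end{corollary}
\begin{proof}
For $K=0$ the constant in \eqref{eq:main} does not depend on $R$, so it suffices to let $R\to\infty$ along a suitable sequence.
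\end{proof}

\begin{remark}[The Dirichlet problem]{\rm
Let $\Omega$ be bounded with $\mm(\X\setminus\Omega)>0$ and let $\bar u\in W^{1,p}(\X,\Y)$ be bounded. Then $\int|\d u|^p\,\d\mm$ has exactly one minimizer among the maps $u\in W^{1,p}(\X,\Y)$ equal to $\bar u$ outside $\Omega$.

For existence, we can project onto a ball containing the range of $\bar u$. The functional is then convex and lower semicontinuous on a bounded, closed and convex subset of $L^2(\Omega,\Y)$, by Lemma \ref{le:int} and Corollary \ref{cor:clos}. For uniqueness, if $u,w$ are minimizers and $m:=\G^{u,w}_{1/2}$, the argument in Step 3 gives $|\d u|=|\d w|=|\d m|$. Then \eqref{eq:mid} shows that $\sfd_\Y(u,w)$ has zero differential, so it vanishes.

By Theorem \ref{thm:main} this minimizer is locally Lipschitz in $\Omega$.
}\fr\end{remark}

\end{document}
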